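# Positivity of Green's functions for higher-order Dirichlet problems in nonsmooth domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet Green's function of $(-\Delta)^s$ is positive in every convex domain sufficiently close to a ball in the Hausdorff distance. This holds for all real $s>1$ and all dimensions $n\ge2$, and it includes clamped plates shaped as regular polygons with many sides. More generally, strict positivity in a $C^1$ domain persists under small Reifenberg flat perturbations. The known perturbation theorems concern integer $s$ and require control of at least the curvature of the boundary. The proof uses Boggio's formula as a model for the solution operator at every boundary point and every scale. It also yields a boundary Harnack inequality in the absence of a maximum principle, and two-sided estimates for the Green's function near the diagonal in all bounded $C^1$ domains.

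## 1 Introduction

We study the sign of solutions to the Dirichlet problem of order $2s>2$ in a bounded open set $\Omega\subset\mathbb R^n$, $n\ge2$:
$$
\begin{cases}(-\Delta)^su=f&\text{in }\Omega,\\ u=0&\text{in }\mathbb R^n\setminus\Omega.\end{cases}\tag{1.1}
$$
Solutions are understood in the energy space. For integer $s$ this is the polyharmonic Dirichlet problem, and for $s=n=2$ it describes a clamped plate under the load $f$. The question is whether $f\ge0$ implies $u\ge0$, that is, whether the Green's function $G_\Omega$ is nonnegative.

For the ball the answer is yes, by an explicit formula of Boggio [4] which extends to all real orders [1, 8]. Boggio and Hadamard conjectured the same for convex plates. This fails for eccentric ellipses and near right angles [5, 16]; see [9] for the history and [2] for fractional counterexamples.

Positive results have mostly come from perturbing the ball. For $n=2$ and integer $s$, Grunau and Sweers [14] treated domains close to a disc in $C^{2s}$, and Sassone [23] weakened this to $C^{s,\gamma}$. For $s=2$ and $n\ge3$, Grunau and Robert [12] treated domains close to a ball in $C^{4,\gamma}$. In general $C^{4,\gamma}$ domains the biharmonic Green's function is positive near the diagonal and satisfies sharp two-sided bounds [12, 13]. Pulst [21] extended this to higher integer orders, and the upper bounds in smooth domains go back to [7].

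All of these results need at least Hölder continuous curvature. They leave open whether curvature is really what governs positivity, and whether the Boggio–Hadamard conjecture holds for all convex domains near the ball. We know of no published positivity result for a polygonal plate, nor for general perturbations of the ball when $s>1$ is not an integer.

Our main result, Theorem 5.6, settles this stability problem. Positivity persists in all domains which are close to the ball and sufficiently flat in the sense of Reifenberg. Corners and fractal boundaries are allowed. In particular, there is $\varepsilon=\varepsilon(n,s)>0$ such that
$$
\Omega\text{ convex},\quad B_1\subset\Omega\subset B_{1+\varepsilon}\quad\Longrightarrow\quad G_\Omega>0 .
$$
Theorem 5.4 gives positivity near the diagonal, with matching upper and lower bounds, in every bounded flat domain. By Proposition 5.5, the estimates of [7, 13, 21] follow in $C^{1,\gamma}$ domains and for all real $s>1$. The constants come from compactness arguments and are not explicit.

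The starting point is an idea of Gimperlein, Stocek and Urzúa-Torres [10]. They use Boggio's operator of real order as a model for the inverse on other domains, and obtain preconditioners whose quality does not depend on the mesh size. Their comparison is between quadratic forms and carries no information about signs. We apply the model separately at each boundary point and each scale, and obtain a pointwise comparison. The errors made at different scales need not be summable, but they affect all solutions through the same scalar factor. This is the boundary Harnack inequality of Theorem 4.5.

Several other ingredients have precedents. Kozlov and Maz'ya [17] isolated a one-dimensional leading term for differential equations near a boundary with small Lipschitz constant. Hölder regularity for polyharmonic problems in Reifenberg flat domains is proved in [18], and regularity for all orders in smooth domains in [11]. We use blow-up arguments in the manner of [12, 22], and a growth dichotomy in the manner of Simon [25]. The form of our estimate is that of Bogdan [3] and Jakubowski [15] for $s\le1$. In that range the maximum principle is available and the theory covers all Lipschitz domains; see [6, 19] for recent developments.

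*Outline of this article:* Section 2 collects function spaces and local estimates. Section 3 introduces the Green's function and derives a boundary expansion in the half-space from Boggio's formula. Section 4 proves the boundary Harnack inequality. Section 5 contains the results on Green's functions, and Section 6 gives examples. Two technical proofs are deferred to the appendices.

## 2 Function Spaces and Local Estimates

Throughout, $n\ge2$, $s>1$, and $A=(-\Delta)^s$ is the Fourier multiplier $|\xi|^{2s}$. Constants in $\lesssim$ and $\approx$ depend only on $n$ and $s$ unless stated otherwise. We write $B_r=B(0,r)$, $H=\{x_n>0\}$ and $d(x)=d_\Omega(x)=\operatorname{dist}(x,\partial\Omega)$.

Let $\|\cdot\|_s$ be the norm of $H^s(\mathbb R^n)$, and $|u|_s^2=\langle Au,u\rangle$. The two are equivalent on functions supported in a fixed bounded set. The space $\widetilde H^s(\Omega)$ is the closure of $C_c^\infty(\Omega)$ in $H^s(\mathbb R^n)$. If $\Omega$ is a half-space or a bounded Lipschitz domain, it consists of all elements of $H^s(\mathbb R^n)$ supported in $\overline\Omega$ [20, Theorem 3.29].

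Since $A$ is nonlocal, we measure size by the weighted averages
$$
T(u;z,r)=r^{2s}\int_{\mathbb R^n}\frac{|u(x)|\,dx}{(r+|x-z|)^{n+2s}},\qquad T(u)=T(u;0,1).
$$
If $T(u)<\infty$, then $Au$ is a distribution. Away from the support of $u$ it is the convolution of $u$ with a multiple of $|x|^{-n-2s}$, the multiple being zero for integer $s$. We call the resulting estimate the *kernel bound*.

For open sets $\Omega$ and $O$, let $\mathcal X(\Omega,O)$ be the space of all $u$ with
$$
T(u)<\infty,\qquad \eta u\in\widetilde H^s(\Omega)\ \text{ for all }\eta\in C_c^\infty(O),\qquad Au\in L^\infty(\Omega\cap O).
$$
For such $u$ we have $Au\in H^{-s}_{\rm loc}(O)$. By density, $\langle Au,w\rangle=\int_\Omega w\,Au$ for all $w\in\widetilde H^s(\Omega)$ with compact support in $O$. On $\mathcal X(\Omega,B(z,r))$ we use the norm
$$
S(u;z,r)=T(u;z,r)+r^{2s}\|Au\|_{L^\infty(\Omega\cap B(z,r))}.
$$
For $B(z',r')\subset B(z,r)$, comparing the weights gives
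$$
T(u;z',r')\lesssim (r/r')^nT(u;z,r),\qquad T(u;z,r)\lesssim (r/r')^{2s}T(u;z',r').\tag{2.1}
$$
The first inequality also holds for $S$.

**Lemma 2.1.** *Let $u\in H^s(\mathbb R^n)$ vanish on a ball of radius $\lambda$ contained in $B_2$. Then*
$$|u|\le|u_1|+C_\lambda(1+|x|)^{\lfloor s\rfloor}|u|_s\quad\text{with}\quad\|u_1\|_{L^2}\le|u|_s.$$
*In particular $T(u)\le C_\lambda|u|_s$.*

*Proof.* Split $u=u_0+u_1$ into frequencies $|\xi|<1$ and $|\xi|\ge1$, and let $k=\lfloor s\rfloor$. Since $2(s-k)<n$, the Cauchy–Schwarz inequality gives $\|\nabla^ku_0\|_\infty\lesssim|u|_s$. Hence $u_0=P+O(|x|^k|u|_s)$ for a polynomial $P$ of degree less than $k$. On the given ball $P=-u_1+O(|u|_s)$, which bounds the coefficients of $P$. ∎

**Lemma 2.2.** *If $T(u)<\infty$ and $Au\in L^\infty(B_1)$, then $\|u\|_{C^1(B_{1/2})}\lesssim T(u)+\|Au\|_{L^\infty(B_1)}$.*

This is standard interior regularity. One cuts off $u$, applies the kernel bound, and convolves with a parametrix of $A$, whose kernel lies in $W^{1,1}$ and is smooth away from the origin.

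The next lemma is a Caccioppoli inequality. Its proof is in Appendix A.

**Lemma 2.3.** *For $\eta\in C_c^\infty(O)$ there is $C=C(\eta,O)$, independent of $\Omega$, such that*
$$\|\eta u\|_s\le C\big(T(u)+\|Au\|_{L^\infty(\Omega\cap O)}\big)\qquad\text{for all }u\in\mathcal X(\Omega,O).$$

From now on, except in Appendix A, $\eta\in C_c^\infty(B_2)$ is a fixed function with $\eta=1$ on $B_1$.

**Lemma 2.4.** *Let $u\in\mathcal X(\Omega,B_7)$ and $g\in\mathcal X(H,B_7)$, with $Ag=0$ in $H\cap B_7\setminus\overline B_{1/4}$. Then*
$$|\langle Ag,\eta u\rangle-\langle Au,\eta g\rangle|\lesssim S(u;0,7)\,T(g).$$

*Proof.* Denote the antisymmetric expression on the left by $Q(u,g)$. Take a smooth partition of unity $\zeta_0+\zeta_1+\zeta_2=1$ with supports in $B_{3/4}$, $\{\frac12\le|x|\le4\}$ and $\{|x|\ge3\}$. Then
$$Q(\zeta_0u,g)=\langle A((1-\eta)g),\zeta_0u\rangle,\qquad Q(\zeta_2u,g)=-\langle A(\zeta_2u),\eta g\rangle.$$
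Both are $O(T(u)T(g))$ by the kernel bound. The same argument applies to $Q(\zeta_1u,\zeta_jg)$ for $j=0,2$. Finally $|Q(\zeta_1u,\zeta_1g)|\lesssim\|\zeta_1u\|_s\|\zeta_1g\|_s$, and Lemma 2.3 bounds both factors. ∎

## 3 Green's Functions

### 3.1 Dirichlet problem in a bounded open set

For bounded $\Omega$ and $f\in L^\infty$, let $G_\Omega f\in\widetilde H^s(\Omega)$ be the Lax–Milgram solution of (1.1). Suppose that the complement of $\Omega$ contains a ball of radius $\lambda$ in $B_2$. Then Lemma 2.1 and the identity $|G_\Omega f|_s^2=\int fG_\Omega f$ give
$$
|G_\Omega f|_s+T(G_\Omega f)\le C_\lambda\qquad\text{if }|f|\le(1+|x|)^{-n-2s}.\tag{3.1}
$$

The operator $A$ has a fundamental solution $\Phi=c|x|^{2s-n}$, with an extra factor $\log(1/|x|)$ when $2s-n\in2\mathbb N_0$. The constant $c$ is positive if $n\ge2s$ [1]. Let $E$ be the product of $\Phi$ with a radial cutoff which is supported in $B_{1/2}$ and equals $1$ near $0$. Then $AE$ is the Dirac measure minus a smooth function $h=O((1+|x|)^{-n-2s})$.

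If $d(x)=1$, convolving $u=G_\Omega f$ with $AE$ and using the symmetry of the solution operator gives
$$
u(x)=\int G_\Omega(x,y)f(y)\,dy,\qquad G_\Omega(x,\cdot):=E(\cdot-x)+G_\Omega[h(\cdot-x)].\tag{3.2}
$$
By scaling, this defines the Green's function for all $x\in\Omega$. The function $G_\Omega(x,\cdot)$ is integrable, belongs to $\mathcal X(\Omega,\mathbb R^n\setminus\{x\})$, and is annihilated by $A$ in $\Omega\setminus\{x\}$.

For distinct $x,y\in\Omega$ put
$$
\rho=\rho(x,y)=d(x)+d(y)+|x-y|,\qquad
F(x,y)=\begin{cases}|x-y|^{2s-n},&n>2s,\\ \log(2\rho/|x-y|),&n=2s,\\ \rho^{2s-n},&n<2s.\end{cases}
$$

**Lemma 3.1.** *Suppose that $B(x,2d(x))\setminus\Omega$ contains a ball of radius $\lambda d(x)$. Then $G_\Omega(x,y)\approx F(x,y)$ for $0<|x-y|\le c_\lambda d(x)$, with constants depending also on $\lambda$.*

*Proof.* Scale to $d(x)=1$. By (3.1) and Lemma 2.2, the second term of $G_\Omega(x,\cdot)$ in (3.2) is bounded in $C^1(B(x,\frac12))$. If $n\ge2s$, the singularity of $E$ dominates it.

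If $n<2s$, then $G_\Omega(x,\cdot)$ is bounded near $x$ and has a uniform modulus of continuity there. It represents evaluation at $x$ in the energy inner product, so $G_\Omega(x,x)=\sup_w w(x)^2/|w|_s^2$, with $w$ ranging over $\widetilde H^s(\Omega)\setminus\{0\}$. A bump function shows that this is $\gtrsim1$. ∎

### 3.2 Solution operator in the ball and in the half-space

For a ball $D=B(x_0,R)$ let $q(x)=(R^2-|x-x_0|^2)_+/R$.

**Theorem 3.2** (Boggio's formula [4, 1, 8]). *There is $k_{n,s}>0$ such that*
$$
G_D(x,y)=k_{n,s}|x-y|^{2s-n}\int_0^{q(x)q(y)/|x-y|^2}\frac{\tau^{s-1}\,d\tau}{(1+\tau)^{n/2}}.
$$

A change of variables turns this into
$$
G_D(x,y)=q(x)^sq(y)^sK_D(x,y),\qquad K_D(x,y)=k_{n,s}\int_0^1\frac{\tau^{s-1}\,d\tau}{\big(|x-y|^2+\tau q(x)q(y)\big)^{n/2}}.\tag{3.3}
$$
As $R\to\infty$, the kernels of $B(Re_n,R)$ increase to a kernel $G_H$, given by (3.3) with $q=2(x_n)_+$. In both cases $K_D$ is smooth and positive on $\overline D\times\overline D$ away from the diagonal. The inequality $(1+\tau)^{-n/2}\le\tau^{-1/2}$ shows that $G_H(x,y)\lesssim|x-y|^{1-n}$ on $B_2\times B_2$. We write
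$$p(x)=(x_n)_+^s,\qquad \kappa=T(p).$$

**Lemma 3.3.** *Let $\psi\in C_c^\infty(H)$ and $g=G_H\psi=\int G_H(\cdot,y)\psi(y)\,dy$.*

*a) We have $g\in\mathcal X(H,\mathbb R^n)$ and $Ag=\psi$ in $H$. Moreover $g=pV$, where $V\in C^\infty(\overline H)$ has bounded derivatives and $V=O(|x|^{-n})$ at infinity. If $0\not\equiv\psi\ge0$, then $V>0$.*

*b) $Ap=0$ in $H$.*

*c) If $\operatorname{supp}\psi\subset B_t$ with $t\le\frac14$, and $\int\psi p=0$, then $T(g)\lesssim t^{n+s+1}\|\psi\|_\infty$.*

*Proof.* a) The functions $G_{B(Re_n,R)}\psi$ converge to $g$ in the norm $T$, by dominated convergence. They are locally bounded in $H^s$ by Lemma 2.3. This gives the first two assertions. The properties of $V$ follow from (3.3), together with the interior smoothness of $g$ near $\operatorname{supp}\psi$.

b) Take $0\not\equiv\psi\ge0$. As $t\to0$, the functions $t^{-s}g(t\,\cdot)$ converge to $V(0)p$ in the norm $T$. On any compact subset of $H$ they are eventually annihilated by $A$.

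c) Let $\|\psi\|_\infty=1$. By scaling, $|g|\lesssim t^{2s}$ on $B_{2t}$. For $|x|\ge2t$ and $|y|\le t$, formula (3.3) gives $|K_H(x,y)-K_H(x,0)|\lesssim t|x|^{-n-1}$. The moment condition removes the contribution of $K_H(x,0)$, so
$$|g(x)|\lesssim t^{n+s+1}|x|^{s-n-1}\qquad(|x|\ge2t).$$
Integrating these bounds proves the claim, because $s>1$. ∎

By duality, part c) says that every solution in the half-space is a multiple of $p$ to leading order.

**Proposition 3.4.** *For $u\in\mathcal X(H,B_1)$ there is $c\in\mathbb R$ such that*
$$|c|\lesssim S(u;0,1),\qquad T(u-cp;0,t)\lesssim t^{s+1}S(u;0,1)\quad(0<t\le1).$$

*Proof.* After a dilation we may assume that $u\in\mathcal X(H,B_8)$ and $S(u;0,8)=1$. Let $\psi$ and $g$ be as in Lemma 3.3 c). We have $\int u\psi=\langle Ag,\eta u\rangle$ and $|\langle Au,\eta g\rangle|\lesssim T(g)$. Lemma 2.4 therefore gives
$$\Big|\int u\psi\Big|\lesssim t^{n+s+1}\|\psi\|_\infty.$$
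This extends to all $\psi\in L^\infty(H\cap B_t)$ with $\int\psi p=0$: approximate boundedly almost everywhere, and correct the moment with a fixed bump function. By the Hahn–Banach theorem there are numbers $c_t$ with
$$\|u-c_tp\|_{L^1(B_t)}\lesssim t^{n+s+1}\qquad(t\le\tfrac14).$$
It follows that $|c_{1/4}|\lesssim1$ and $|c_t-c_{t'}|\lesssim t$ for $t/2\le t'\le t$. Thus $c_t$ tends to a limit $c$ as $t\to0$, and the last display holds with $c$ in place of $c_t$. Summing over dyadic annuli,
$$T(u-cp;0,t)\lesssim\sum_{j\ge0}2^{-2sj}(2^jt)^{s+1}+t^{2s}\lesssim t^{s+1}.\qquad∎$$

## 4 Dirichlet Problems in Flat Domains

**Definition 4.1.** An open set $\Omega$ is *$(\delta,r_0)$-flat* if for all $z\in\partial\Omega$ and $0<r\le r_0$ there is a unit vector $\nu=\nu(z,r)$ with
$$
\{x\in B(z,r):(x-z)\cdot\nu>\delta r\}\subset\Omega\cap B(z,r)\subset\{x:(x-z)\cdot\nu>-\delta r\}.\tag{4.1}
$$

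This is Reifenberg flatness. A bounded $C^1$ domain has this property for every $\delta>0$, with $r_0$ depending on $\delta$.

We always take $\delta<\frac14$, and we use the approach regions
$$\Gamma(z)=\{x\in\Omega:|x-z|\le4d(x)\}.$$
For $2t\le r_0$, the point $z^t:=z+t\nu(z,2t)$ lies in $\Omega$ and has $d(z^t)\ge t/2$. In particular $z^t\in\Gamma(z)$.

### 4.1 Comparison with the half-space

**Lemma 4.2.** *There is $C_0=C_0(n,s)\ge1$, and for every $t_0\in(0,\frac14)$ there is $\delta(t_0)\in(0,t_0/8)$, with the following property. Let $0\in\partial\Omega$, and let (4.1) hold for $z=0$, $r=1$, $\nu=e_n$ and $\delta=\delta(t_0)$. Let $u\in\mathcal X(\Omega,B_1)$ with $S(u;0,1)=1$. Then there is $c\in\mathbb R$ such that for all $t\in[t_0,\frac14]$*
$$
T(u-cp;0,t)+\big|S(u;0,t)-\kappa|c|t^s\big|\le C_0t^{s+1},\tag{4.2}
$$
$$
|u(x)-cp(x)|\le C_0t^{s+1}\quad\text{and}\quad x_n\ge t/8\qquad\text{for }x\in\Gamma(0),\ |x|=t.\tag{4.3}
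$$

*Proof.* We first bound $T(u-cp;0,t)$. Fix $t_0$, and consider any sequence $(\Omega_k,u_k)$ satisfying the hypotheses with $\delta_k\to0$. Let $\zeta\in C_c^\infty(B_1)$ equal $1$ on $B_{3/4}$.

By Lemma 2.3, a subsequence of $\zeta u_k$ converges weakly in $H^s$ and strongly in $L^1$ to some $w$ supported in $\overline H$. The kernel bound gives $|A(\zeta u_k)|\lesssim1$ in $\Omega_k\cap B_{1/2}$. Hence $w\in\mathcal X(H,B_{1/2})$ and $S(w;0,\frac12)\lesssim1$.

Let $c$ be given by Proposition 3.4 for $w$. Since $T((1-\zeta)u_k;0,t)\lesssim t^{2s}$, we obtain
$$T(u_k-cp;0,t)\le Ct^{s+1}+t_0^{-n}\|\zeta u_k-w\|_{L^1}\le(C+1)t^{s+1}$$
for large $k$ and all $t\in[t_0,\frac14]$, with $C=C(n,s)$. Arguing by contradiction, this bound holds for all $(\Omega,u)$ once $\delta$ is small.

The rest of (4.2) follows because $T(p;0,t)=\kappa t^s$ and $0\le S(u;0,t)-T(u;0,t)\le t^{2s}$. For $x$ as in (4.3), the inclusion $B(x,t/4)\subset\Omega\cap B_1$ gives $x_n\ge t/4-\delta\ge t/8$. In $B(x,t/8)$ we have $A(u-cp)=Au$, and Lemma 2.2 yields (4.3). ∎

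Fix $\alpha\in(0,1)$ and put $\omega=(1-\alpha)/2$. Choose $\theta\in(0,1)$ so small that
$$2C_0\max\{1,8^s\kappa\}\,\theta^\omega\le\tfrac14,\tag{4.4}$$
and let $\delta_\alpha=\delta(\theta^3)$. Note that $\theta^{1-\omega}\le\theta^\omega\le\frac18$. In the rest of this section $\Omega$ is $(\delta_\alpha,r_0)$-flat, and constants may depend on $\alpha$.

**Definition 4.3.** Let $z\in\partial\Omega$ and $r\le r_0$. A function $u\in\mathcal X(\Omega,B(z,r))$ is *nondegenerate at $(z,r)$* if
$$S(u;z,\theta r)>\theta^{s+1-\omega}S(u;z,r).$$
Otherwise it is *degenerate at $(z,r)$*.

The following lemma replaces the maximum principle and Hopf's lemma.

**Lemma 4.4.** *Let $u$ be nondegenerate at $(z,r)$.*

*a) For $0<t\le\theta r$ we have $\frac12\theta^s\le S(u;z,\theta t)/S(u;z,t)\le2\theta^s$. In particular $u$ is nondegenerate at $(z,t)$.*

*b) On $\Gamma(z)\cap\overline B(z,\theta r)$ the function $u$ has a constant strict sign, and $|u(x)|\approx S(u;z,|x-z|)$.*

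*c) For $0<t\le t'\le r$,*
$$(t/t')^{s+\omega}\lesssim S(u;z,t)/S(u;z,t')\lesssim(t/t')^{s-\omega}.$$

*Proof.* Normalize to the situation of Lemma 4.2, with $t_0=\theta^3$. Nondegeneracy and (4.2) at $t=\theta$ give $\kappa|c|\ge\frac12\theta^{1-\omega}$. By (4.4), for $t\in[\theta^3,\theta]$ and $x\in\Gamma(0)$ with $|x|=t$, both
$$\frac{S(u;0,t)}{\kappa|c|t^s}\qquad\text{and}\qquad\frac{u(x)}{cp(x)}$$
lie in $[\frac34,\frac54]$. This proves a) for $\theta^2r\le t\le\theta r$, and b) on the shell $\theta^2r\le|x-z|\le\theta r$.

Since $u$ is nondegenerate at $(z,\theta r)$, the argument can be repeated at every scale $\theta^jr$. Consecutive shells share a point $z^t$, so the sign never changes. Part c) follows by iterating a), using (2.1) for intermediate radii and Definition 4.3 for radii in $[\theta r,r]$. ∎

### 4.2 Boundary Harnack inequality

**Theorem 4.5.** *There are $\mu,C>0$, depending only on $n,s,\alpha$, with the following property. Let $\Omega$ be $(\delta_\alpha,r_0)$-flat, $z\in\partial\Omega$, $r\le r_0$ and $u,v\in\mathcal X(\Omega,B(z,r))$. Assume that $v$ is nondegenerate at $(z,r)$. Then $v$ has a constant strict sign in $U=\Omega\cap B(z,\mu r)$, it satisfies $|v|\le CS(v;z,r)$ there, and*
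$$
\Big\|\frac uv\Big\|_{L^\infty(U)}+r^\alpha\Big[\frac uv\Big]_{C^\alpha(U)}\le C\,\frac{S(u;z,r)}{S(v;z,r)}.
$$

*Proof.* We may assume that $r=1$ and $S(u;z,1)=S(v;z,1)=1$.

*Step 1: Nearby boundary points.* Let $m\ge1$, $R=\theta^m/2$ and $z'\in\partial\Omega\cap B(z,R/2)$. By (2.1) and Lemma 4.4 c),
$$S(v;z',R)\gtrsim S(v;z,R/2)\gtrsim\theta^{m(s+\omega)}.$$
If $v$ were degenerate at $(z',\theta^j/2)$ for all $0\le j<m$, we would have $S(v;z',R)\lesssim\theta^{m(s+1-\omega)}$. The constants do not depend on $m$, and $\omega<1-\omega$. So we can fix $m=m(n,s,\alpha)$ for which the two bounds are incompatible.

By Lemma 4.4 a), $v$ is then nondegenerate at $(z',t)$ for all $t\le R$, and
$$S(v;z',\theta R)\ge\tfrac12\theta^sS(v;z',R),\qquad S(v;z',R)\approx1.\tag{4.5}$$

*Step 2: Sign and boundedness.* Let $\mu_1=\theta R/8$ and $x\in\Omega\cap B(z,\mu_1)$. Let $z'$ be a boundary point nearest to $x$, so that $|z'-z|\le\theta R/4$. Both $x$ and the fixed point $z^{\theta R/2}$ lie in $\Gamma(z')\cap B(z',\theta R)$. By Lemma 4.4, $v$ has the same strict sign at these two points, and $|v(x)|\lesssim1$.

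Put $a=u(x)/v(x)$ and $w=u-av$. Since $w(x)=0$, Lemma 4.4 b) shows that
$$w\text{ is degenerate at }(z',t)\quad\text{whenever }d(x)/\theta\le t\le R.\tag{4.6}$$
Taking $t=R$ gives
$$|a|\,S(v;z',\theta R)\le S(u;z',\theta R)+\theta^{s+1-\omega}\big(S(u;z',R)+|a|\,S(v;z',R)\big).$$
By (4.5), the last term can be absorbed on the left. Hence $|a|\lesssim1$. This proves all assertions except the Hölder estimate, with $\mu_1$ in place of $\mu$.

*Step 3: Hölder continuity.* Let $x,x'\in\Omega\cap B(z,\mu)$ with $\mu=\mu_1R/6$, and keep $z'$, $a$ and $w$ from Step 2. Put $t=2(d(x)+|x-x'|)/\mu_1\le R$. Iterating (4.6), and using Lemma 4.4 c) for $v$, we get
$$S(w;z',t)\lesssim t^{s+1-\omega},\qquad S(v;z',t)\gtrsim t^{s+\omega}.$$
Since $x'\in B(z',\mu_1t)$, the result of Step 2 for the pair $w,v$ at $(z',t)$ gives
$$\Big|\frac{u(x')}{v(x')}-\frac{u(x)}{v(x)}\Big|=\Big|\frac{w(x')}{v(x')}\Big|\lesssim t^{1-2\omega}=t^\alpha.$$
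This is the required bound if $|x-x'|\ge d(x)/2$.

Otherwise $t\approx d(x)$ and $x'\in\Gamma(z')$, so $|v(x')|\approx S(v;z',t)$. Lemma 2.2 in $B(x,d(x))$ gives $|w(x')|\lesssim t^{-1}|x-x'|\,S(w;z',t)$. The quotient is therefore $O(t^{\alpha-1}|x-x'|)=O(|x-x'|^\alpha)$. ∎

**Remark 4.6.** Positivity of $v$ cannot replace nondegeneracy. For $s=2$ and $\Omega=H$, take $u=(x_n)_+^2$ and $v=(x_n)_+^3$. Nondegenerate functions at every boundary point are constructed in Step 1 of the proof of Theorem 5.4.

## 5 Pointwise Estimates and Positivity

From now on $\alpha=\frac12$, so that $\omega=\frac14$.

### 5.1 Converging domains

We write $\Omega_k\to D$ if every compact subset of $D$ is eventually contained in $\Omega_k$, and every compact subset of $\mathbb R^n\setminus\overline D$ is eventually disjoint from $\Omega_k$.

In this subsection the sets $\Omega_k$ are bounded and $(\delta_{1/2},r_0)$-flat for a fixed $r_0$, and $\Omega_k\to D$. We assume that either $D=H$, or $D$ is a bounded $C^1$ domain and all $\Omega_k$ lie in a fixed ball. We abbreviate $G_k=G_{\Omega_k}$.

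**Lemma 5.1.** *For large $k$, the quantity $T(G_kf)$ is bounded uniformly in $k$ and in $f$ with $|f|\le(1+|x|)^{-n-2s}$. For $f\in C_c^\infty(D)$ we have $G_kf\to G_Df$ locally uniformly in $D$. If $D$ is bounded, this also holds for $f=1$.*

*Proof.* If $D$ is bounded, then $G_kf$ is bounded in $H^s$. For fixed $f$, every weak limit is supported in $\overline D$ and solves the equation in $D$, so it equals $G_Df$.

Let $D=H$. The bound is (3.1). For $f\in C_c^\infty(H)$, Lemma 2.3 gives local compactness of $G_kf$, and Lemma 2.1 makes the tails uniformly small. So every subsequence has a further subsequence converging in the norm $T$ to some $u\in\mathcal X(H,\mathbb R^n)$ with $Au=f$ in $H$.

Lemma 2.1 at scale $R$ gives $T(u;0,R)=O(R^{s-n/2})$. Thus $w=u-G_Hf$ satisfies $Aw=0$ in $H$ and $T(w;0,R)=o(R^s)$ as $R\to\infty$. By Proposition 3.4, $T(w)\lesssim R^{-s}T(w;0,R)\to0$, so $w=0$.

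In both cases Lemma 2.2 makes the convergence locally uniform in $D$. ∎

Let $x\in\overline D$. We call a sequence $(u_k)$ *admissible at $x$* if, for some $r>0$ and all large $k$, we have $u_k\in\mathcal X(\Omega_k,B(x,r))$ with $S(u_k;x,r)$ bounded. An admissible sequence $(v_k)$ is a *reference sequence at $x$* if, near $x$, it converges locally uniformly in $D$ to a function $v\ge c\,d_D^{\,s+1/4}$ with $c>0$.

**Lemma 5.2.** *Let $(v_k)$ be a reference sequence and $(u_k)$ an admissible sequence at $x$. Let $x_k\in\Omega_k$ with $x_k\to x$.*

*a) For large $k$ we have $v_k(x_k)>0$, and $u_k(x_k)/v_k(x_k)$ is bounded.*

*b) If $u_k\to u$ pointwise in $D$ near $x$, then $u_k(x_k)/v_k(x_k)\to\lim_{D\ni x'\to x}u(x')/v(x')$.*

*c) If $z_k\in\partial\Omega_k$ and $z_k\to x$, there is $r'>0$ such that $v_k$ is nondegenerate at $(z_k,r')$ for large $k$.*

*Proof.* For $x\in D$, parts a) and b) follow from Lemma 2.2, and c) is void.

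Let $x\in\partial D$. Points $z_k$ as in c) exist because $\Omega_k\to D$. Put $R=\min\{r/2,r_0\}$. The lower bound on $v$ gives
$$\liminf_kS(v_k;z_k,t)\ge c't^{s+1/4}\qquad\text{for all small }t.$$
Degeneracy at $(z_k,\theta^jR)$ for all $j<m$ would give $S(v_k;z_k,\theta^mR)\le C\theta^{m(s+3/4)}$. For a suitable fixed $m$ and all large $k$ this is impossible. So c) holds with $r'=\theta^mR$, and $S(v_k;z_k,r')$ is bounded below.

By Theorem 4.5, $v_k$ has a constant sign on $\Omega_k\cap B(z_k,\mu r')$. The sign is positive because $v>0$. The quotients $u_k/v_k$ are bounded in $C^{1/2}$ on these sets. This gives a), and b) follows by comparing $x_k$ with a fixed point $x'\in D$ close to $x$. ∎

Applying this lemma in each variable in turn transfers lower bounds from $G_D$ to $G_k$.

**Lemma 5.3.** *Let $x\ne y$ be points of $\overline D$, with reference sequences $v_k\to v$ at $x$ and $\tilde v_k\to\tilde v$ at $y$. Assume that*
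$$G_D(x',y')\ge c\,v(x')\tilde v(y')\qquad\text{for }(x',y')\in D\times D\text{ near }(x,y).$$
*If $x_k,y_k\in\Omega_k$ converge to $x,y$, then the sequence $G_k(x_k,y_k)/(v_k(x_k)\tilde v_k(y_k))$ is bounded for large $k$, and its lower limit is at least $c$.*

*Proof.* Let $w_k=G_k(x_k,\cdot)/v_k(x_k)$ and $f_k=(1+|\cdot|)^{-n-2s}\operatorname{sign}w_k$. Then
$$T(w_k)=(G_kf_k)(x_k)/v_k(x_k),$$
which is bounded by Lemmas 5.1 and 5.2 a). Since $Aw_k=0$ in $\Omega_k\setminus\{x_k\}$, the sequence $(w_k)$ is admissible at $y$. Lemma 5.2 a) at $y$ gives the boundedness.

By Lemma 2.2, every subsequence of $(w_k)$ has a further subsequence converging locally uniformly in $D$ near $y$, say to $w$. For $0\le f\in C_c^\infty(D)$ supported near $y$, Lemmas 5.1 and 5.2 b) give
$$\int wf=\lim_k\frac{(G_kf)(x_k)}{v_k(x_k)}=\lim_{x'\to x}\frac{(G_Df)(x')}{v(x')}\ge c\int\tilde vf.$$
Hence $w\ge c\tilde v$ near $y$, and Lemma 5.2 b) at $y$ completes the proof. ∎

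### 5.2 Two-sided estimates

In a nonsmooth domain the weight $d^s$ of Boggio's formula has to be replaced. We use
$$
\varphi(x)=\varphi_\Omega(x)=\int_\Omega|G_\Omega(x,y)|\,dy=\max_{|f|\le1}|(G_\Omega f)(x)|,
$$
and the comparison kernel
$$
M_\Omega(x,y)=\frac{\varphi(x)\varphi(y)}{\big(\sup_{\Omega\cap B(x,\rho)}\varphi\big)^2}\,F(x,y),\qquad\rho=\rho(x,y).
$$

**Theorem 5.4.** *There is $\delta_*=\delta_*(n,s)\in(0,\delta_{1/2}]$ with the following property. Let $\Omega$ be bounded and $(\delta_*,r_0)$-flat. Then there are $r_1,C>0$, depending only on $n,s,r_0$ and an upper bound for $\operatorname{diam}\Omega$, such that*
$$
|G_\Omega(x,y)|\le CM_\Omega(x,y)\quad\text{for all }x\ne y,\qquad
G_\Omega(x,y)\ge C^{-1}M_\Omega(x,y)\quad\text{for }0<|x-y|\le r_1.
$$
*With constants of the same kind, $d^{s+1/4}\lesssim\varphi\lesssim1$, and $M_\Omega(x,y)\approx\varphi(x)\varphi(y)$ for $|x-y|\ge r_1$.*

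*Proof.* We begin with an observation. If $\Omega_k$ is $(1/k,k)$-flat and $0\in\partial\Omega_k$, then after a rotation a subsequence satisfies $\Omega_k\to H$. Indeed, along a diagonal subsequence the vectors $\nu(0,R)$ converge for each $R\in\mathbb N$. By (4.1), restricted to $B_1$, all the limits coincide.

*Step 1: Nondegenerate solutions exist.* We claim that some integer $k=k_1\ge1/\delta_{1/2}$ has the following property. If $\Omega$ is bounded and $(1/k,k)$-flat with $0\in\partial\Omega$, then there is $f$ with $|f|\le1$ such that $v=G_\Omega f$ is nondegenerate at $(0,1/k)$ and $T(v)\ge1/k$.

Otherwise there are counterexamples $\Omega_k\to H$. Fix $0\not\equiv f\in C_c^\infty(H)$ with $0\le f\le1$. By Lemmas 3.3 a) and 5.1, $(G_kf)$ is a reference sequence at $0$, and $T(G_kf)$ is bounded below. Lemmas 5.2 c) and 4.4 a) give a contradiction.

*Step 2: The estimate at a single scale.* We claim that some integer $k=k_2\ge1/\delta_{1/2}$ has the following property. Let $\Omega$ be bounded and $(1/k,k)$-flat, let $\rho(x,y)=1$, let $0$ be a boundary point nearest to $x$, and let $v$ be nondegenerate at $(0,k)$. Then $v(x)v(y)>0$ and
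$$
\frac1k\le\frac{G_\Omega(x,y)\,S(v;0,1)^2}{v(x)v(y)F(x,y)}\le k.\tag{5.1}
$$

Otherwise there are counterexamples with $\Omega_k\to H$, $x_k\to x$, $y_k\to y$ and $S(v_k;0,1)=1$. For fixed $R\ge5$ and large $k$, Lemma 4.4 c) gives $S(v_k;0,R)\lesssim R^{s+1/4}$. Lemma 4.2, applied in $B_R$ with $t=t_0=1/R$, then provides numbers $c_k$ with
$$T(v_k-c_kp)+\big|1-\kappa|c_k|\big|\lesssim R^{-3/4}.$$
As $R$ is arbitrary, after changing signs we have $v_k\to p/\kappa$ in the norm $T$. By Lemma 2.2, $(v_k)$ is a reference sequence at every point of $\overline H$.

If $x\ne y$, then (3.3) verifies the hypothesis of Lemma 5.3 with some $c>0$, and $F(x_k,y_k)$ has a finite positive limit. If $x=y$, then $d_{\Omega_k}(x_k)\to\frac12$, so $x\in H$ and Lemma 3.1 applies. In both cases the ratio in (5.1) eventually stays in a compact subset of $(0,\infty)$. This is a contradiction.

*Step 3: The weight $\varphi$.* Put $\delta_*=1/\max\{k_1,k_2\}$ and scale to $r_0=1$. Constants may now depend on the bound for the diameter. By Step 1 and (2.1), with $r_2=k_1^{-2}$, for every $z\in\partial\Omega$ there is $v_z=G_\Omega f_z$ with $|f_z|\le1$ such that
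$$v_z\text{ is nondegenerate at }(z,r_2),\qquad S(v_z;z,r_2)\gtrsim1.$$
The energy estimate gives $S(G_\Omega f;z,r_2)\lesssim1$ for all $|f|\le1$. Hence Theorem 4.5 implies
$$|v_z|\le\varphi\lesssim|v_z|\lesssim1\qquad\text{in }\Omega\cap B(z,\mu r_2).\tag{5.2}$$
On any set $\{d\ge c\}$ we have $\varphi\approx1$, with constants depending on $c$. The upper bound is Lemma 2.2. The lower bound follows by writing a bump function $w$ as $G_\Omega(Aw)$. Together with (5.2) and Lemma 4.4, this gives $d^{s+1/4}\lesssim\varphi\lesssim1$.

*Step 4: Conclusion.* Let $z$ be a boundary point nearest to $x$. Since $\rho\ge2d(x)$,
$$B(z,\rho/2)\subset B(x,\rho)\subset B(z,2\rho).$$

Suppose first that $\rho\le r_3$, for a small constant $r_3$. Then $\sup_{B(x,\rho)}\varphi\approx S(v_z;z,\rho)$. The lower bound follows from (5.2) and Lemma 4.4 at the point $z^{\rho/4}$. The upper bound follows from (5.2), Theorem 4.5 at $(z,2\rho/\mu)$ and Lemma 4.4 c). Moreover $v_z$ is nondegenerate at $(z,k_2\rho)$. Rescaling (5.1) and using (5.2), we get $G_\Omega(x,y)\approx M_\Omega(x,y)$.

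Whenever $\rho$ is bounded below, $B(x,\rho)$ contains a point with $d\gtrsim1$, and so $M_\Omega\approx\varphi(x)\varphi(y)F(x,y)$. If $\rho>r_3$ and $|x-y|\le r_1$ with $r_1$ small, then $d(x),d(y)\ge r_3/4$. By (4.1), the set $B(x,2d(x))\setminus\Omega$ contains a ball of radius $\frac14\min\{d(x),1\}$. Lemma 3.1 now gives $G_\Omega\approx F\approx M_\Omega$.

Finally let $|x-y|\ge r_1$. Then $F\approx1$ and $M_\Omega\approx\varphi(x)\varphi(y)$. The function $u=G_\Omega(x,\cdot)$ has $L^1$ norm $\varphi(x)$, and $Au=0$ in $\Omega\cap B(y,r_1)$. Put $t=\min\{\theta r_2,r_1/2\}$. If $d(y)<\mu t$, let $z'$ be a boundary point nearest to $y$. Theorem 4.5 at $(z',t)$ gives
$$|u(y)|\lesssim\varphi(x)|v_{z'}(y)|\le\varphi(x)\varphi(y).$$
If $d(y)\ge\mu t$, the same bound follows from Lemma 2.2. ∎

For slightly smoother boundaries the weight is the one in Boggio's formula. The proof is in Appendix B.

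**Proposition 5.5.** *Let $\Omega$ be a bounded $C^{1,\gamma}$ domain, $0<\gamma\le1$. Then, with constants depending on $\Omega$,*
$$\varphi\approx d^s,\qquad M_\Omega(x,y)\approx\Big(\frac{d(x)d(y)}{\rho(x,y)^2}\Big)^sF(x,y).$$

Combined with Theorem 5.4, this gives $G_\Omega(x,y)+Cd(x)^sd(y)^s\approx M_\Omega(x,y)$ for a sufficiently large $C$. For $s=2$ and $C^{4,\gamma}$ domains, that is the estimate of [13].

### 5.3 Stability of positivity

We call a bounded domain $D$ *strictly positive* if $G_D(x,y)\ge c\,\varphi_D(x)\varphi_D(y)$ for some $c>0$ and all $x\ne y$. Balls are strictly positive, because $K_D$ in (3.3) is bounded below and $\varphi_D\approx q^s$ by Proposition 5.5.

**Theorem 5.6.** *Let $n\ge2$, $s>1$ and $r_0>0$. Let $D$ be a ball or, more generally, a strictly positive bounded $C^1$ domain. There are $\varepsilon,C>0$ such that every $(\delta_*,r_0)$-flat open set $\Omega$ with*
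$$\{x\in D:d_D(x)>\varepsilon\}\subset\Omega\subset\{x:\operatorname{dist}(x,D)<\varepsilon\}$$
*satisfies*
$$0<C^{-1}M_\Omega(x,y)\le G_\Omega(x,y)\le CM_\Omega(x,y)\qquad\text{for all distinct }x,y\in\Omega.$$

*Proof.* The upper bound is part of Theorem 5.4. If the lower bound fails, there are such sets $\Omega_k$ with $\varepsilon=1/k$, and points with
$$G_k(x_k,y_k)<M_{\Omega_k}(x_k,y_k)/k.$$
The constants of Theorem 5.4 are uniform in $k$. Hence $|x_k-y_k|>r_1$ for large $k$, and
$$G_k(x_k,y_k)\le\frac Ck\,\varphi_{\Omega_k}(x_k)\,\varphi_{\Omega_k}(y_k).\tag{5.3}$$
Along a subsequence, $x_k\to x$ and $y_k\to y$ with $x\ne y$.

By Lemma 5.1, the functions $v_k=G_k1$ converge to $G_D1=\varphi_D$. Theorem 5.4 for $D$ gives $\varphi_D\gtrsim d_D^{\,s+1/4}$. So $(v_k)$ is a reference sequence at both $x$ and $y$.

Write $\varphi_{\Omega_k}(x_k)=(G_kf_k)(x_k)$ with $|f_k|\le1$. Lemma 5.2 a) gives $\varphi_{\Omega_k}(x_k)\le C'v_k(x_k)$, and the same holds at $y_k$. On the other hand, strict positivity of $D$ and Lemma 5.3 give
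$$G_k(x_k,y_k)\ge\tfrac c2\,v_k(x_k)v_k(y_k)>0$$
for large $k$. This contradicts (5.3). ∎

**Remark 5.7.** Flatness cannot be omitted from Theorem 5.6. For $s=n=2$, the Green's function changes sign near an interior right angle [5, 16], and an arbitrarily small right-angled tip can be attached to the disc.

## 6 Examples

**Example 1** (Convex domains). There is $\varepsilon=\varepsilon(n,s)>0$ such that $G_\Omega>0$ for every convex open set with $B_1\subset\Omega\subset B_{1+\varepsilon}$.

To see this, we check flatness with $r_0=\delta_*/2$. For $w\in\partial\Omega$, let $N_w$ be the outer unit normal of a supporting hyperplane at $w$. Then $N_w\cdot w\ge1$, and so $|N_w-w/|w||\le\sqrt{2\varepsilon}$. For boundary points with $|w-z|<r\le r_0$ and small $\varepsilon$, it follows that
$$|N_w-N_z|\le2\sqrt{2\varepsilon}+r_0\le\delta_*.$$
Let $\nu=-N_z$. Since $(w-z)\cdot N_w\ge0$, we obtain $(w-z)\cdot\nu\le\delta_*r$. The convex set on the left of (4.1) therefore does not meet $\partial\Omega$. It contains the point $z-\frac r2z/|z|$ of $\Omega$, so it lies in $\Omega$. The other inclusion in (4.1) holds by convexity, and Theorem 5.6 applies.

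**Example 2** (Polygonal plates). The regular $N$-gon circumscribed about the unit disc has circumradius $1/\cos(\pi/N)$. By Example 1, for all sufficiently large $N$, a clamped plate of this shape is deflected upwards at every interior point by every nonzero upward load.

**Example 3** (Mapped balls). Let $\chi:\mathbb R^n\to\mathbb R^n$ satisfy
$$\|\chi-\mathrm{id}\|_\infty+\operatorname{Lip}(\chi-\mathrm{id})\le\varepsilon\le\tfrac12,$$
and let $\Omega=\chi(B_1)$. Then $B_{1-\varepsilon}\subset\Omega\subset B_{1+\varepsilon}$. Also $\Omega$ is $(2\varepsilon+2r_0,r_0)$-flat, with $\nu=-z$ at the point $\chi(z)$. Hence $G_\Omega>0$ for $\varepsilon\le\varepsilon(n,s)$.

If in addition $\chi$ is of class $C^{1,\gamma}$, with no smallness assumption on that norm, then Proposition 5.5 gives
$$G_\Omega(\chi(x),\chi(y))\approx G_{B_1}(x,y),$$
with constants depending on $\chi$. So Boggio's kernel, transported to $\Omega$ as in [10], is pointwise equivalent to the true Green's function.

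## Appendix A. Proof of Lemma 2.3

Let $L=T(u)+\|Au\|_{L^\infty(\Omega\cap O)}$. Choose cutoffs $\eta_j$, $j\ge0$, supported in a fixed compact subset of $O$, such that:

- $\eta_0=1$ on $\operatorname{supp}\eta$;
- $\eta_{j+1}=1$ within distance $c2^{-j}$ of $\operatorname{supp}\eta_j$;
- $|\partial^\beta\eta_j|\le C_\beta2^{j|\beta|}$ for all multi-indices $\beta$.

Put $a_j=\|\eta_ju\|_s$ and $w=\eta_{j+1}u$. Below, $N$ and $N'$ depend only on $n$ and $s$. We have
$$|\eta_ju|_s^2=\langle Au,\eta_j^2u\rangle-\langle A(u-w),\eta_j^2u\rangle+\langle[A,\eta_j]w,\eta_ju\rangle.$$
Since $\eta_j^2u\in\widetilde H^s(\Omega)$, the first term is at most $CLa_j$. The second is at most $C2^{Nj}La_j$ by the kernel bound. For the third we use
$$\big||\xi|^{2s}-|\xi'|^{2s}\big|\lesssim(1+|\xi-\xi'|)^{2s}(1+|\xi|)^s(1+|\xi'|)^{s-1}.$$
With Young's inequality this gives $\|[A,\eta_j]w\|_{-s}\le C2^{Nj}\|w\|_{s-1}$. Therefore
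$$a_j\le C2^{Nj}\big(L+\|w\|_{s-1}\big).$$

Splitting frequencies at $1/\tau$, for $0<\tau<1$, gives $\|w\|_{s-1}\le\tau a_{j+1}+C\tau^{-N}\|w\|_{L^1}$. Also $\|w\|_{L^1}\le CL$. Taking $\tau=\tau_0/(C2^{Nj})$, we obtain
$$a_j\le\tau_0a_{j+1}+C(\tau_0)2^{N'j}L,$$
where $N'$ does not depend on $\tau_0$. Since $u\in H^s_{\rm loc}(O)$, we may enlarge $N'$ so that also $a_j\le C(u)2^{N'j}$. Iterating with $\tau_0=2^{-N'-1}$ yields $a_0\le CL$. ∎

## Appendix B. Proof of Proposition 5.5

We make the duality argument of Proposition 3.4 quantitative by translating across the boundary, in the spirit of Savaré [24]. Write $\psi_t=t^{-n}\psi(\cdot/t)$.

**Lemma B.1.** *Fix $\psi\in C_c^\infty(H\cap B_1)$ with $\int\psi p=0$. There are $C,N$ with the following property. If $0<\delta,t\le\frac14$,*
$$B_8\cap\{x_n>\delta\}\subset\Omega\cap B_8\subset\{x_n>-\delta\},$$
*and $u\in\mathcal X(\Omega,B_8)$, then*
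$$\Big|\int u\psi_t\Big|\le C\big(t^{s+1}+\delta^{1/4}t^{-N}\big)S(u;0,8).$$

*Proof.* Let $S(u;0,8)=1$. Put $\tilde u=u(\cdot-\delta e_n)$, $\tilde\Omega=\Omega+\delta e_n$ and $g=G_H\psi_t$. Then $\tilde u\in\mathcal X(\tilde\Omega,B_7)$ and $\eta\tilde u\in\widetilde H^s(H)$. By Lemma 3.3 c), $T(g)\lesssim t^{s+1}$. Lemma 2.4 gives
$$\int\tilde u\psi_t=\langle Ag,\eta\tilde u\rangle=\langle A\tilde u,\eta g\rangle+O(t^{s+1}).$$

The translate $g^\delta=(\eta g)(\cdot-2\delta e_n)$ belongs to $\widetilde H^s(\tilde\Omega)$ and is supported in $B_3$. Hence $|\langle A\tilde u,g^\delta\rangle|\lesssim T(g)$. By Lemma 2.3 and the kernel bound,
$$|\langle A\tilde u,\eta g-g^\delta\rangle|\lesssim\|\eta g-g^\delta\|_s\lesssim\delta^{1/4}\|\eta g\|_{s+1/4}.$$
By scaling and Lemma 3.3 a), $g=t^{s-n}p\,V(\cdot/t)$ for a fixed smooth $V$ with bounded derivatives. Since $p\in H^{s+1/4}_{\rm loc}$, we get $\|\eta g\|_{s+1/4}\lesssim t^{-N}$. Finally $|\int(u-\tilde u)\psi_t|\lesssim\delta t^{-n-1}$. ∎

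*Proof of Proposition 5.5.* Let $z\in\partial\Omega$, and choose coordinates in which $z=0$ and the inner normal is $e_n$. Let $v=\pm v_z$ be the function from (5.2), with the sign that makes it positive near $z$. All constants below are uniform in $z$.

Fix $0\not\equiv\zeta\in C_c^\infty(B(e_n/2,1/8))$ with $\zeta\ge0$, and put
$$a(r)=r^{-s}\int v\,\zeta_r.$$
For small $r$ the support of $\zeta_r$ lies in $\Gamma(0)$. Lemma 4.4 then gives $a(r)\approx r^{-s}S(v;0,r)$.

The function $\psi=\zeta-2^s\zeta_{1/2}$ satisfies $\int\psi p=0$, and
$$a(r)-a(r/2)=r^{-s}\int v\,\psi_r.$$
Apply Lemma B.1 to $v(R\,\cdot)$, with $R=r/t$ small and $\delta=CR^\gamma$. By Lemma 4.4 c), $S(v;0,8R)\lesssim t^{-s-1/4}S(v;0,r)$. Hence
$$|a(r)-a(r/2)|\lesssim\big(t^{3/4}+(r/t)^{\gamma/4}\,t^{-N-s-1/4}\big)\,a(r).$$
Take $t=r^\sigma$ with $\sigma>0$ small. Then $a(r/2)/a(r)=1+O(r^{\sigma'})$ for some $\sigma'>0$.

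The product of these ratios over dyadic scales below a small fixed radius $r_*$ is bounded above and below. Since $a(r)\approx1$ on $[r_*/2,r_*]$, it follows that $S(v_z;z,r)\approx r^s$ for all $r\le r_*$.

For $x$ near $\partial\Omega$ with nearest boundary point $z$, (5.2) and Lemma 4.4 b) now give
$$\varphi(x)\approx S(v_z;z,d(x))\approx d(x)^s.$$
Away from the boundary both sides are comparable to $1$. The formula for $M_\Omega$ follows because $\sup_{\Omega\cap B(x,\rho)}d\approx\rho$. ∎
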